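\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ep}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\Ob}{\overline\Omega}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Vortex filaments in a superconducting sample]{Asymptotics for the time-dependent Ginzburg-Landau equations with magnetic field on three-dimensional domains}
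\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the time-dependent Ginzburg-Landau equations of superconductivity on a smooth bounded domain in $\RR^3$, with the natural boundary conditions and an applied field of strength $O(|\log\ep|)$. For initial data whose energy relative to the Meissner state is $O(|\log\ep|)$, we prove that the limiting energy consists of a smooth part, governed by a linear equation, and a family of rectifiable vortex filaments. For all times, in the sense of Brakke, the filaments move with free boundary by their curvature plus the Lorentz force of the Meissner current. The domain need not be convex and the data need not be well prepared.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and statement of main result}
Let $\Omega\subset\RR^3$ be a smooth bounded domain with outer normal $n$. A superconductor occupying $\Omega$ is described by an order parameter $u:\Omega\to\CC$, a vector potential $\cA$ and a scalar potential $\Phi$. In the applied field $h\mathbf H$, where $h\geq0$ and $\mathbf H$ is a fixed smooth vector field on $\Ob$, they evolve by the equations of Schmid and Gor'kov-\'Eliashberg:
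\begin{equation}\label{TDGL}
\left\{
\begin{aligned}
\partial_tu-i\Phi u&=(\nabla-i\cA)^2u+\ep^{-2}(1-|u|^2)u&&\text{in }\Omega,\\
\partial_t\cA-\nabla\Phi&=-\curl(\curl\cA-h\mathbf H)+\langle iu,(\nabla-i\cA)u\rangle&&\text{in }\Omega,\\
n\cdot(\nabla-i\cA)u&=0,\qquad(\curl\cA-h\mathbf H)\times n=0&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
Here $\langle z,w\rangle=\operatorname{Re}(z\bar w)$. We consider solutions that are smooth on $\Ob\times(0,\infty)$, with $(u,\cA)$ continuous in $H^1$ at $t=0$; see \cite{du} for the existence theory. The system is the gradient flow of
\begin{equation}\label{gibbs}
\int_\Omega\frac{|(\nabla-i\cA)u|^2}{2}+W+\frac{|\curl\cA-h\mathbf H|^2}{2},\qquad\text{where }W=\frac{(1-|u|^2)^2}{4\ep^2}.
\end{equation}
We are interested in the London limit $\ep\to0$, with $h$ at most of the order $L=|\log\ep|$ of the first critical field.

In this limit the zeros of $u$ form filaments. Formal asymptotics, going back to Chapman and Richardson \cite{cr}, predict that a filament moves by its curvature plus a Lorentz force. The corresponding law for point vortices in the plane was justified by Spirn \cite{spirn} and by Sandier and Serfaty \cite{ss1}. In higher dimensions and without magnetic field, motion by curvature was obtained by Jerrard and Soner \cite{js1} and Lin \cite{lin} while the limit is smooth. Following work of Ambrosio and Soner \cite{as} and Lin and Rivi\`ere \cite{lr}, Bethuel, Orlandi and Smets \cite{bospara} obtained it through singularities on the whole space. For \eqref{TDGL} itself, to our knowledge, the law has remained unproved.

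One of the obstacles is the boundary. For the stationary equation without magnetic field, Cheng \cite{cheng} showed how to overcome it under the Neumann condition. Even reflection produces a solution for a metric which is only Lipschitz, and this is still enough for the monotonicity formula and the $\eta$-ellipticity theorem of Bethuel, Brezis and Orlandi \cite{bbo}. We apply this idea to the time slices of \eqref{TDGL}, and thereby establish the law of motion for all times and up to the boundary.

To state the result, let $A_0$ be the smooth solution of the London problem
\begin{equation}\label{london}
\curl(\curl A_0-\mathbf H)+A_0=0\text{ in }\Omega,\qquad(\curl A_0-\mathbf H)\times n=0\text{ on }\partial\Omega.
\end{equation}
It satisfies $\Div A_0=0$, and $A_0\cdot n=0$ on $\partial\Omega$. We subtract the Meissner potential $a=hA_0$, as is customary, and set
\[
A=\cA-a,\qquad D=\nabla-iA,\qquad B=\curl A,\qquad j=\langle iu,Du\rangle.
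\]
The free energy density and the vorticity are
\[
e=\frac{|Du|^2}{2}+W+\frac{|B|^2}{2},\qquad J=\curl j+B.
\]
We identify $1$-currents with vector-valued measures.

\begin{defi}
A vector field $X\in C^1(\Ob;\RR^3)$ is \emph{admissible} if $X\cdot n=0$ on $\partial\Omega$.
\end{defi}

\begin{thm}\label{main}
Let $\ep_k\to0$, $L_k=|\log\ep_k|$ and $h_k/L_k\to h_*\in[0,\infty)$, and put $j_M=-h_*A_0$. Let $(u_k,\cA_k,\Phi_k)$ solve \eqref{TDGL} with parameters $\ep_k,h_k$, and assume that
\begin{equation}\label{initial}
|u_k(\cdot,0)|\leq1,\qquad\int_\Omega e_k(\cdot,0)\leq K_0L_k.
\end{equation}
Then, along a subsequence, there are a vector field $\omega$, nonnegative measures $\nu^t$ on $\Ob$ and integer rectifiable $1$-currents $S^t$ without boundary in $\Omega$, with the following properties.
\begin{enumerate}
\item For every $t\geq0$,
\[
L_k^{-1}e_k(\cdot,t)\,dx\to\tfrac12\left(|\omega|^2+|\curl\omega|^2\right)dx+\nu^t,\qquad J_k(\cdot,t)\to2\pi S^t,
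\]
as measures on $\Ob$ and as distributions in $\Omega$, respectively. We have $\pi|S^t|\leq\nu^t$, and $t\mapsto S^t$ is weakly continuous on $[0,\infty)$. The field $\omega$ is smooth on $\Ob\times(0,\infty)$ and solves
\begin{equation}\label{omegaeq}
\partial_t\omega=\Delta\omega-\omega\text{ in }\Omega,\qquad\omega\cdot n=0,\quad\curl\omega\times n=0\text{ on }\partial\Omega.
\end{equation}
\item For a.e. $t$, the set $\Sigma_t=\supp\nu^t$ is countably $1$-rectifiable, of finite length, and
\[
\nu^t=\theta\,\cH^1\llcorner\Sigma_t,\qquad S^t=q\,\tau\,\cH^1\llcorner\Sigma_t.
\]
Here $\theta\geq\theta_0$ for an absolute constant $\theta_0>0$, $\tau$ is a unit tangent, and $q$ is an integer with $\pi|q|\leq\theta$ and $q=0$ on $\partial\Omega$.
\item There is a vector field $\kappa$, square integrable for $d\nu^tdt$ on bounded time intervals, normal to $\Sigma_t$ and tangent to $\partial\Omega$ on $\Sigma_t\cap\partial\Omega$, such that for a.e. $t$
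\begin{equation}\label{firstvar}
\int\Div_{\Sigma_t}X\,d\nu^t=-\int\kappa\cdot X\,d\nu^t\qquad\text{for all admissible }X.
\end{equation}
\item The filaments move with velocity
\begin{equation}\label{law}
v=\kappa+\frac{2\pi q}{\theta}\,j_M\times\tau.
\end{equation}
Precisely, for all $0\leq t_1<t_2$ and all nonnegative $\phi\in C^1(\Ob\times[t_1,t_2])$,
\begin{equation}\label{brakke}
\left[\int\phi\,d\nu^t\right]_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\partial_t\phi+(\nabla\phi-\phi\kappa)\cdot v\,d\nu^tdt,
\end{equation}
and $\partial_tS^t=\curl(v\times S^t)$ as distributions in $\Omega\times(0,\infty)$.
\end{enumerate}
\end{thm}

\begin{rmk}
Some comments on the statement are in order.
\begin{enumerate}
\item On a filament with $\theta=\pi$ and $q=1$, the law reads $v=\kappa+2j_M\times\tau$. For smooth arcs, \eqref{firstvar} says that $\kappa$ is the curvature vector and that the arcs meet $\partial\Omega$ orthogonally. When $h_*=0$, we obtain the free boundary Brakke inequality of Edelen \cite{edelen}.
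\item Brakke's inequality alone allows mass to disappear suddenly. The bound $\pi|S^t|\leq\nu^t$ and the continuity of $S^t$ prevent this for filaments carrying vorticity. In the other direction, $\phi=1$ in \eqref{brakke} gives $\nu^t(\Ob)\leq\nu^0(\Ob)\exp(t\|j_M\|_\infty^2)$. Thus a field of order $L$ does not nucleate filaments from data with $\nu^0=0$.
\item We do not claim that $\theta/\pi$ is an integer. Without magnetic field this fails already for stationary solutions \cite{ps}. We also do not address uniqueness of the limit flow, or the variant of \eqref{TDGL} that includes the field outside $\Omega$.
\end{enumerate}
\end{rmk}

\begin{rmk}
The closest further results known to us are the following.
\begin{enumerate}
\item The theorem of \cite{bospara} was extended to closed manifolds by Colinet \cite{colinet}. Parise, Pigati and Stern \cite{pps} obtained integral Brakke flows from the self-dual Higgs flow on closed manifolds, where the penetration depth is comparable to $\ep$. Neither work has a boundary or an applied field.
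\item Free boundary Brakke flows of hypersurfaces arise from the scalar Allen-Cahn equation, by Mizuno and Tonegawa \cite{mt} and Kagaya \cite{kagaya}.
\item Stationary equations with a drift of order $L$ were treated in \cite{bosring} in the interior, and by Chiron \cite{chiron}, who also used reflection, at the boundary. For filaments of energy minimizers near the first critical field, see Rom\'an, Sandier and Serfaty \cite{rss}.
\end{enumerate}
\end{rmk}

\subsection{Outline of proof}
We use no parabolic monotonicity formula. We view a time slice as an elliptic problem with an $L^2$ error, as R\"oger and Sch\"atzle \cite{rs} and Sato \cite{sato} did in the scalar case. In dimension three this error is subcritical.

\vskip2mm
\noindent\textbf{Step 1: The energy bound.} The applied field enters the conservation laws only through the space-time vorticity. The Jacobian estimate of Jerrard and Soner \cite{js2}, with time rescaled as in \cite{ss2}, then propagates \eqref{initial}.

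\vskip2mm
\noindent\textbf{Step 2: $\eta$-ellipticity for time slices.} We reflect as in \cite{cheng} and prove a monotonicity formula for the Lipschitz metric, handling the drift by the Jacobian estimate as in \cite{bosring}. For $\eta$-ellipticity we follow \cite{bbo} in selecting a good scale and bounding the Newtonian potential of the vorticity. The scale is so small that the Euclidean Helmholtz decomposition suffices, so the Green matrix estimates of \cite{cheng} are not needed. Away from the filaments we use only integral estimates, which is why convexity plays no role.

\vskip2mm
\noindent\textbf{Step 3: The limit.} As in \cite{bospara}, the smooth part obeys its own conservation laws and can be subtracted. The remainder is rectifiable by \cite{adhr}, and the trace argument of \cite{as} identifies its stress. Finally we show that the vorticity is transported by the same velocity as the energy, which identifies the work done by the Lorentz force. This rests on a tangency property of the velocity like that in \cite{mr}.

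\subsection{Organization of the paper}
Section 2 fixes notation. Step 1 occupies Section 3, and Step 2 occupies Sections 4 and 5. Sections 6 and 7 describe the regular and singular parts of the limit, and Section 8 derives the law of motion.

\section{Notation and terminology}
\subsection{Basic conventions}
We often drop the index $k$, and we write
\[
e^0=\tfrac12|\nabla u|^2+W
\]
for the energy density without magnetic field. A quantity is \emph{negligible} if it is $O(\ep^c)$ for some $c>0$. The implied constant may depend on the data, a time horizon, the Lipschitz norm of a test field and other fixed parameters. A negligible quantity remains negligible when multiplied by a power of $L$. Euclidean balls in $\RR^3$ are denoted by $\mathbb B_r(x)$. We freely use the standard div-curl estimates and Helmholtz decompositions, for which see \cite[Chapter I]{gr}.

\subsection{Local coordinates}
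Let $\widehat\Omega$ be the double of $\Ob$ along $\partial\Omega$. Near $\partial\Omega$ we use Fermi coordinates, with $y^3$ the signed distance to $\partial\Omega$. The doubled metric
\[
g=\sum_{l,m\leq2}g_{lm}(y^1,y^2,|y^3|)\,dy^ldy^m+(dy^3)^2
\]
is Lipschitz, and we denote its distance by $d$. Functions are extended evenly. For vector fields, the tangential components are extended evenly and the normal component oddly. This preserves H\"older and Lipschitz continuity if the field is tangent to $\partial\Omega$.

Composing finitely many charts with affine maps, we obtain for each $x\in\widehat\Omega$ a chart centered at $x$ in which $g_{lm}(0)=\delta_{lm}$ and $|\partial g|\leq C$. We let $B_r(x)=\{|y|<r\}$ in this chart. For $r\leq r_0$ and $r_0$ small, $B_r(x)$ lies between the $d$-balls of radii $0.9r$ and $1.1r$.

\subsection{Jacobians}
We need two results of Jerrard and Soner \cite[Theorems 2.1 and 5.2]{js2}; see also \cite{abo}. Part (1) is stated there in the plane, and extends by Fubini's theorem.

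\begin{lemm}\label{JS}
Let $U\subset\RR^d$ be bounded and open, $d\geq2$.
\begin{enumerate}
\item There are absolute constants $C_0,\gamma>0$, and $C=C(U)$, such that for $u\in H^1(U;\CC)$, $\ep<1/2$ and $\phi\in C^{0,1}_c(U)$,
\[
\left|\int\phi\,\langle i\partial_lu,\partial_mu\rangle\right|\leq\frac{C_0}{L}\|\phi\|_\infty\int_{\supp\phi}e^0+C\ep^\gamma\|\phi\|_{C^{0,1}}\left(1+\int_Ue^0\right).
\]
\item If $\int_Ue^0_k\leq CL_k$, then along a subsequence the two-forms $d\langle iu_k,du_k\rangle$, tested against compactly supported Lipschitz forms, converge to $2\pi$ times the dual of an integer rectifiable $(d-2)$-current $S$ without boundary. Moreover $\pi|S|$ is at most any weak limit of $L_k^{-1}e_k^0\,dx$.
\end{enumerate}
\end{lemm}

\section{Basic properties of solutions}
\subsection{Conservation laws}
Set $D_t=\partial_t-i\Phi$ and
\[
E=\partial_tA-\nabla\Phi,\qquad j_0=\langle iu,D_tu\rangle,\qquad V=\partial_tj-\nabla j_0+E,
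\]
so that $\partial_tJ=\curl V$. The maximum principle gives $|u|\leq1$. By \eqref{london}, the system becomes
\begin{equation}\label{reduced}
\begin{aligned}
D\cdot Du+\ep^{-2}(1-|u|^2)u&=D_tu+2i\,a\cdot Du+|a|^2u,\\
j-\curl B&=E-(1-|u|^2)a,
\end{aligned}
\end{equation}
with $n\cdot Du=0$ and $B\times n=0$ on $\partial\Omega$. Pairing the first equation with $iu$ gives
\begin{equation}\label{charge}
j_0=\Div\left(j+(1-|u|^2)a\right).
\end{equation}

Theorem \ref{main} is gauge invariant, so we may assume $\Div A=0$, $A\cdot n=0$ and $\int_\Omega\Phi=0$. The harmonic fields tangent to $\partial\Omega$ with periods in $2\pi\mathbb Z$ form a full lattice. After a further time-independent change of gauge, we therefore have $\|A(0)\|_2\leq C(1+\|B(0)\|_2)$. Put
\[
\cF(t)=\int_\Omega e+|A|^2,\qquad\cD(t)=\int_\Omega|D_tu|^2+|E|^2.
\]
Since $\partial_tA$ and $\nabla\Phi$ are orthogonal in $L^2$,
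\begin{equation}\label{gauge}
\|\partial_tA\|_2^2+\|\Phi\|_{H^1}^2+\|\partial_tu\|_2^2\leq C\cD,\qquad\|A\|_{H^1}^2+\int_\Omega e^0\leq C\cF.
\end{equation}
We also introduce
\begin{gather*}
\tilde e=e-\tfrac12|a|^2(1-|u|^2),\qquad p=\langle D_tu,Du\rangle+E\times B,\\
T=(e-|B|^2)I-\langle Du\otimes Du\rangle+B\otimes B.
\end{gather*}

\begin{lemm}
We have $p\cdot n=0$ on $\partial\Omega$ and
\begin{equation}\label{energyid}
\partial_t\tilde e=\Div p-|D_tu|^2-|E|^2+a\cdot V.
\end{equation}
For every admissible $X$,
\begin{equation}\label{stressid}
\int_\Omega T:\nabla X=\int_\Omega p\cdot X+J\cdot(a\times X)+\tfrac12(1-|u|^2)\Div(|a|^2X).
\end{equation}
\end{lemm}
\begin{proof}
We have $[D_t,D]=-iE$, and $[D_X,D_Y]=-iB\cdot(X\times Y)$ for constant vectors $X,Y$. Hence
\begin{align*}
V&=2\langle iD_tu,Du\rangle+(1-|u|^2)E,\\
J\cdot(X\times Y)&=2\langle iD_Xu,D_Yu\rangle+(1-|u|^2)B\cdot(X\times Y).
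\end{align*}
Denote the left-hand sides of \eqref{reduced} by $R_1$ and $R_2$. The same commutation relations give
\[
\partial_te=\Div p-\langle R_1,D_tu\rangle-R_2\cdot E,\qquad\Div T=-\langle R_1,Du\rangle-R_2\times B.
\]
Now substitute the right-hand sides of \eqref{reduced}. The boundary conditions give $p\cdot n=0$, and $X\cdot Tn=0$ for admissible $X$, so no boundary terms appear in \eqref{stressid}.
\end{proof}

\subsection{The energy bound}
Fix $t^*>0$. Constants in this subsection may depend on $t^*$. The energy \eqref{gibbs} is initially $O(L^2)$ and decreases at the rate $\cD$. Together with \eqref{gauge}, this gives the crude bound
\begin{equation}\label{crude}
\sup_{[0,t^*]}\cF+\int_0^{t^*}\cD\leq CL^2.
\end{equation}
In particular $\|1-|u|^2\|_2$ and $\|\tilde e-e\|_1$ are negligible.

\begin{lemm}\label{vort}
Let $Y$ be a Lipschitz vector field. The following hold up to negligible errors, which are uniform in $t\in[0,t^*]$ and in the interval $I\subset[0,t^*]$.
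\begin{enumerate}
\item If $Y\times n=0$ on $\partial\Omega$, then $\left|\int_\Omega J\cdot Y\right|\leq CL^{-1}\|Y\|_\infty\cF(t)$.
\item If $Y=Y(x,t)$ satisfies $Y\cdot n=0$ on $\partial\Omega$, and $\Lambda\geq1$ is fixed, then
\[
\left|\int_I\int_\Omega V\cdot Y\right|\leq\frac CL\|Y\|_\infty\left(\Lambda^{-1}\int_I\cD+\Lambda\iint_{(\Omega\times I)\cap\supp Y}e^0\right),
\]
with $C$ independent of $\Lambda$.
\end{enumerate}
\end{lemm}
\begin{proof}
We have
\begin{equation}\label{ungauged}
\begin{aligned}
J&=\curl\langle iu,\nabla u\rangle+\curl\left((1-|u|^2)A\right),\\
V&=2\langle i\partial_tu,\nabla u\rangle+\partial_t\left((1-|u|^2)A\right)-\nabla\left((1-|u|^2)\Phi\right).
\end{aligned}
\end{equation}
After integration by parts, the terms containing $1-|u|^2$ contribute negligible amounts, by \eqref{gauge} and \eqref{crude}. The conditions on $Y$ remove the integrals over $\partial\Omega$.

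For the remaining terms, take a partition of unity and reflect $u$ in the boundary charts. The function $\langle i\partial_lu,\partial_mu\rangle$ is odd in $y^3$ if exactly one index equals $3$, and even otherwise. In both (1) and (2), the coefficients multiplying the odd functions vanish on $\{y^3=0\}$. Extending each coefficient with the matching parity thus gives a Lipschitz function and doubles the integral. Lemma \ref{JS}(1) now proves (1).

For (2), multiply $Y$ by a Lipschitz function of $t$ which has compact support in the interior of $I$ and equals $1$ except on a set of length $O(\ep^{\gamma/2})$. By Cauchy-Schwarz and \eqref{crude}, the change is negligible. Then apply Lemma \ref{JS}(1) in the variables $(y,\Lambda t)$. The integral to be estimated is unchanged, while the energy becomes $\iint\frac12\Lambda^{-1}|\partial_tu|^2+\Lambda e^0$. We conclude by \eqref{gauge}.
\end{proof}

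\begin{prop}\label{apriori}
For $\ep$ small, $\sup_{[0,t^*]}\cF+\int_0^{t^*}\cD\leq CL$. Moreover, if $I\subset[0,t^*]$ has length $\delta\leq1$ and $Y$ is as in Lemma \ref{vort}(2), then
\begin{equation}\label{short}
\frac1L\int_I\int_\Omega|p|\leq C\delta^{1/2},\qquad\limsup_{k\to\infty}\left|\int_I\int_\Omega V_k\cdot Y\right|\leq C\delta^{1/2}\|Y\|_\infty.
\end{equation}
\end{prop}
\begin{proof}
Integrate \eqref{energyid} and use Lemma \ref{vort}(2) with $Y=A_0$. Add the inequality $\frac d{dt}\|A\|_2^2=2\int A\cdot E\leq\frac14\cD+4\cF$. Since $h\leq CL$, we obtain
\[
\cF(t)+\frac34\int_0^t\cD\leq CL+C\Lambda^{-1}\int_0^t\cD+C\Lambda\int_0^t\cF.
\]
Fix $\Lambda$ large and apply Gronwall's lemma. Then \eqref{short} follows from Cauchy-Schwarz, and from Lemma \ref{vort}(2) with $\Lambda=\delta^{-1/2}$.
\end{proof}

\subsection{Time slices}
\begin{defi}
A smooth map $u:\Ob\to\CC$ with $|u|\leq1$ is a \emph{$K$-almost solution} if
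\begin{equation}\label{almost}
\Delta u+\ep^{-2}(1-|u|^2)u=R\equiv f+2i\,b\cdot\nabla u+|b|^2u\text{ in }\Omega,\qquad\partial_nu=0\text{ on }\partial\Omega,
\end{equation}
where $b$ is a real vector field with $\Div b=0$ and $b\cdot n=0$, and
\[
\int_\Omega e^0+\|f\|_2^2+\|b\|_{H^2}\leq KL.
\]
\end{defi}

Since $H^2\subset C^{0,1/2}$, an almost solution satisfies $\|b\|_{C^{0,1/2}}\leq CL$ and $\|R\|_2\leq CL^2$. Its even extension is $C^1$ and piecewise smooth. It solves \eqref{almost} on $(\widehat\Omega,g)$ with the reflected $f$ and $b$, and these two bounds persist.

\begin{lemm}\label{slice}
Suppose $0<t\leq t^*$ and $\cD(t)\leq KL$. Then $\|A(t)\|_{H^2}\leq CL^{1/2}$ and $u(\cdot,t)$ is a $C$-almost solution, where $C$ depends on $K$, $t^*$ and the data.
\end{lemm}
\begin{proof}
By \eqref{reduced}, $\|\curl B\|_2\leq CL^{1/2}$. The conditions $\Div B=0$ and $B\times n=0$ then bound $B$ in $H^1$, and the gauge conditions bound $A$ in $H^2$. The first equation in \eqref{TDGL} is \eqref{almost} with $f=D_tu$ and $b=a+A$.
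\end{proof}

\section{Energy monotonicity formula}
In this section and the next, $u$ is a $K$-almost solution extended to $\widehat\Omega$, and $\ep$ is small in terms of $K$ and $\Omega$. Fix a smooth nonincreasing function $\xi$ with $\xi=1$ on $[0,1/2]$ and $\xi=0$ on $[1,\infty)$. In the chart centered at $x$, write $s=|y|/r$, let $\partial_\varrho$ be the radial derivative, and define
\begin{gather*}
m(x,r)=\frac1r\int_{B_r(x)}e^0,\qquad\Theta(x,r)=\frac1r\int\xi(s)\,e^0,\\
Q(x,r)=\frac1r\int2\xi(s)W+s|\xi'(s)|\,|\partial_\varrho u|^2.
\end{gather*}
Integrals are taken with respect to the volume of $g$. Note that $\Theta(x,r)\leq m(x,r)\leq2\Theta(x,2r)$.

\begin{prop}\label{mono}
There are $r_0,C>0$, depending only on $K$ and $\Omega$, such that for $x\in\widehat\Omega$ and $0<\rho<r\leq r_0$ we have $m(x,r)\leq CL$ and
\begin{equation}\label{monoeq}
\left|\Theta(x,r)-\Theta(x,\rho)-\int_\rho^rQ(x,\sigma)\frac{d\sigma}{\sigma}\right|\leq Cr^{1/4}L.
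\end{equation}
\end{prop}
\begin{proof}
We suppress $x$. Pair \eqref{almost} with $du(X)$, where $X=\xi(|y|/r)\,y$. This gives
\[
\int\langle R,du(X)\rangle=\int e^0\Div_gX-\tfrac12(\mathcal L_Xg)(\nabla u,\nabla u).
\]
Since $g(0)=\delta$ and $g$ is Lipschitz, the integrand on the right equals
\[
(\xi+s\xi')e^0+2\xi W-s\xi'|\partial_\varrho u|^2+O(r)\,e^0\,\mathbf 1_{B_r}.
\]
As $r\Theta'=-r^{-1}\int(\xi+s\xi')e^0$, we find
\begin{equation}\label{poho}
|r\Theta'(r)-Q(r)|\leq Cr\,m(r)+\frac1r\left|\int\langle R,du(X)\rangle\right|.
\end{equation}
We claim that the right-hand side is at most $Cr^{1/4}(m(r)+L)$.

If $r\leq L^{-8}$, the last term is at most $C\|R\|_2(rm)^{1/2}\leq Cr^{1/4}m^{1/2}$.

If $r\geq L^{-8}$, we treat the three parts of $R$ separately. The part $f$ contributes at most $C(Lrm)^{1/2}$. Next,
\[
\int|b|^2\langle u,du(X)\rangle=\frac12\int(1-|u|^2)\Div_g(|b|^2X)
\]
is negligible. Finally, in the term $\int\langle i\,du(b),du(X)\rangle$ we mollify $b$ at scale $\ep^\gamma$. By the H\"older bound, this has a negligible effect, and the mollified field has Lipschitz norm at most $CL\ep^{-\gamma/2}$. Since $|b||X|\leq CLr$, Lemma \ref{JS}(1) bounds the term by $Cr\int_{B_r}e^0$ plus a negligible error. Negligible errors divided by $r\geq L^{-8}$ are smaller than $r^{1/4}L$, so the claim follows.

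Let $M=\sup_{r\leq r_0}m(r)$, which is finite because $u$ is Lipschitz. For $r\leq r_0/2$, integrating \eqref{poho} and using $Q\geq0$ gives
\[
m(r)\leq2\Theta(2r)\leq2\Theta(r_0)+Cr_0^{1/4}(M+L).
\]
For $r_0/2\leq r\leq r_0$ we have $m(r)\leq CL/r_0$. Choosing $r_0$ with $Cr_0^{1/4}\leq1/2$, we conclude that $M\leq CL$. Integrating \eqref{poho} once more gives \eqref{monoeq}.
\end{proof}

\section{The $\eta$-ellipticity theorem}
The constants $c,C$ in this section are absolute. The dependence on $K$ and $\Omega$ enters only through negligible errors.

\begin{thm}\label{eta}
There is an absolute constant $\eta>0$ with the following property. If $u$ is a $K$-almost solution, $\ep\leq\ep_0(K,\Omega)$ and $\Theta(x,\ep^{1/2})\leq\eta L$, then $|u(x)|\geq1/2$.
\end{thm}

\subsection{Estimates at the scale $\ep$}
We have no pointwise gradient bound, since $f$ is controlled only in $L^2$. The next lemma replaces it.

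\begin{lemm}\label{micro}
Let $0<\beta\leq1/2$ and $\lambda=|\nabla u|^2\mathbf 1_{\{|u|<1-\beta\}}$. For all $x\in\widehat\Omega$:
\begin{enumerate}
\item $\int_{B_{5\ep}(x)}|\nabla u|^2/d(x,\cdot)\leq C$;
\item if $|u(x)|\leq1-\beta$, then $\int_{B_\ep(x)}W\geq c\beta^8\ep$;
\item if $\ep\leq\rho\leq r_0/3$, then $\int_{B_\rho(x)}\lambda\leq C\beta^{-8}\int_{B_{3\rho}(x)}W$.
\end{enumerate}
\end{lemm}
\begin{proof}
The map $\tilde u(y)=u(\ep y)$ is bounded by $1$, and the $L^2(B_{10})$-norm of its Laplacian is at most $C+C\ep^{1/2}\|R\|_2\leq C$. The interior $H^2$ estimate for Lipschitz coefficients bounds $\tilde u$ in $W^{1,6}(B_5)$ and in $C^{0,1/2}(B_5)$. H\"older's inequality gives (1). In case (2), we have $|u|\leq1-\beta/2$ on a ball of radius $c\beta^2\ep$, which gives the lower bound.

For (3), choose a maximal disjoint family of balls $B_\ep(x_l)$ with $x_l\in B_\rho(x)$ and $|u(x_l)|<1-\beta$. They lie in $B_{3\rho}(x)$, and the balls $B_{5\ep}(x_l)$ cover $B_\rho(x)\cap\{|u|<1-\beta\}$. Each of the larger balls carries Dirichlet energy at most $C\ep$ by (1), and we conclude by (2).
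\end{proof}

\subsection{Proof of Theorem \ref{eta}}
Let $\beta\leq1/4$ and $\eta\leq1$ be constants to be chosen. At scales below $\ep^{1/2}$ the error in \eqref{monoeq} is negligible. We take $\ep$ so small that all negligible errors are less than $\eta$.

\vskip2mm
\noindent\textbf{Step 1: Choice of scale.}
By \eqref{monoeq}, $\int_{\ep^{3/4}}^{\ep^{1/2}}Q(x,\sigma)\,d\sigma/\sigma\leq2\eta L$. Averaging, we find $r\in[\ep^{3/4},\ep^{1/2}/50]$ with
\[
Q(x,r)+\int_r^{50r}Q(x,\sigma)\frac{d\sigma}\sigma\leq C\eta.
\]
Put $\vartheta=\Theta(x,r)$. From \eqref{monoeq}, the definition of $Q$ and Lemma \ref{micro}(3),
\begin{equation}\label{goodscale}
m(x,25r)\leq C(\vartheta+\eta),\qquad\frac1r\int_{B_{3r}(x)}W\leq C\eta,\qquad\frac1r\int_{B_r(x)}\lambda\leq C\beta^{-8}\eta.
\end{equation}

Let $x'\in B_r(x)$, so that $B_r(x)\subset B_{3r}(x')$ and $B_{18r}(x')\subset B_{25r}(x)$. For $\ep\leq\rho\leq3r$, Lemma \ref{micro}(3) gives $\rho^{-1}\int_{B_\rho(x')}\lambda\leq C\beta^{-8}Q(x',6\rho)$. Using Lemma \ref{micro}(1) and \eqref{monoeq} centered at $x'$, we obtain
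\begin{equation}\label{newton}
\begin{aligned}
\int_{B_r(x)}\frac{\lambda}{d(x',\cdot)}&\leq C+Cm(x',3r)+C\beta^{-8}\int_{6\ep}^{18r}Q(x',\sigma)\frac{d\sigma}\sigma\\
&\leq C\beta^{-8}(1+\vartheta).
\end{aligned}
\end{equation}

We now rescale $B_r(x)$ to the unit ball $B_1$, keeping the notation. The parameter $\ep/r$, the norm $\|R\|_{L^2(B_1)}$ and the difference $g-\delta$ are then negligible, while the energy is $O(L)$. We may therefore use the Euclidean metric in the integrals below, at a negligible cost. The bound on $Q(x,r)$ becomes
\begin{equation}\label{radial}
\int_{B_1}|\xi'|^2|\partial_\varrho u|^2\leq C\eta.
\end{equation}

\vskip2mm
\noindent\textbf{Step 2: The current.}
Decompose $\jmath=\langle iu,\nabla u\rangle$ orthogonally in $L^2(B_1)$ as
\[
\jmath=\nabla\varphi+\curl\psi,
\]
with $\int\varphi=0$, $\psi\times n=0$ on $\partial B_1$ and $\|\psi\|_{H^1}\leq C\|\curl\psi\|_2$. Choose a smooth function $\chi$ on $[0,1]$ with $\chi(t)=1$ for $t\leq1-2\beta$, $\chi(t)=1/t$ for $t\geq1-\beta$, $|\chi'|\leq C$ and $|1-\chi^2|\leq C\beta$. The field $\chi(|u|)^2\jmath$ is the current of the map $\chi(|u|)u$, which has modulus one where $|u|\geq1-\beta$. Hence $|\curl(\chi^2\jmath)|\leq C\lambda$, and
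\begin{align*}
\|\curl\psi\|_2^2&=\int(1-\chi^2)\jmath\cdot\curl\psi+\int\curl(\chi^2\jmath)\cdot\psi\\
&\leq C\beta\|\jmath\|_2\|\curl\psi\|_2+C\|\psi\|_{H^1}\left(\int_{B_1}\int_{B_1}\frac{\lambda(y)\lambda(z)}{|y-z|}\,dy\,dz\right)^{1/2}.
\end{align*}
In the last line we extended $|\psi|$ to $H^1(\RR^3)$ and used the formula for the $\dot H^{-1}$-norm. By \eqref{goodscale} and \eqref{newton},
\[
\|\curl\psi\|_2\leq C\beta\|\jmath\|_2+C\beta^{-8}\eta^{1/2}(1+\vartheta)^{1/2}.
\]
Next, test the identity $\Div_g\jmath=\langle iu,R\rangle$ against $\xi\varphi$. Since $\xi$ is radial, \eqref{radial} and the Poincar\'e inequality give
\[
\left|\int\xi\,\jmath\cdot\nabla\varphi\right|\leq C\eta^{1/2}\|\jmath\|_2+\eta.
\]
As $\|\jmath\|_2^2\leq C(\vartheta+\eta)$, the last two estimates yield
\begin{equation}\label{current}
\int\xi|\jmath|^2\leq C\beta\vartheta+C\beta^{-8}\eta^{1/2}(1+\vartheta).
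\end{equation}

\vskip2mm
\noindent\textbf{Step 3: The modulus.}
With $w=1-|u|^2$, we have
\[
|\nabla u|^2=|\jmath|^2+\tfrac14|\nabla w|^2+w|\nabla u|^2,\qquad w|\nabla u|^2\leq2\beta|\nabla u|^2+\lambda.
\]
The equation implies $-\frac12\Delta_gw\leq|\nabla u|^2+\langle u,R\rangle$. Test it against $\xi w$. Since $\|w\|_2$ and $\|R\|_2$ are negligible, we get $\int\xi|\nabla w|^2\leq2\int\xi w|\nabla u|^2+\eta$. Hence, by \eqref{goodscale},
\begin{equation}\label{modulus}
\int\xi\left(e^0-\tfrac12|\jmath|^2\right)\leq C\beta\vartheta+C\beta^{-8}\eta.
\end{equation}

\vskip2mm
\noindent\textbf{Step 4: Conclusion.}
Adding \eqref{current} and \eqref{modulus} gives
\[
\vartheta\leq C\beta\vartheta+C\beta^{-8}\eta^{1/2}(1+\vartheta).
\]
Fix $\beta$ with $C\beta\leq1/4$. For $\eta$ small we obtain $\vartheta\leq C\eta^{1/2}$. In the original variables, \eqref{monoeq} now gives
\[
\frac1\ep\int_{B_\ep(x)}W\leq2\Theta(x,2\ep)\leq C\eta^{1/2}.
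\]
If $\eta$ is small enough, Lemma \ref{micro}(2), applied with $1/2$ in place of $\beta$, forces $|u(x)|>1/2$.\qed

\medskip
Combining the theorem with \eqref{monoeq} gives the form we shall use.

\begin{coro}\label{etacoro}
There is $r_1=r_1(K,\Omega)>0$ such that, if $\ep\leq\ep_0$, $\ep^{1/2}\leq r\leq r_1$ and $m(x,r)\leq\eta L/2$, then $|u(x)|\geq1/2$.
\end{coro}

\section{Convergence of solutions I: The regular part}
We return to the sequence in Theorem \ref{main}. Subsequences are chosen for each time horizon, and then diagonally.

\subsection{Convergence at all times}
Write $\mu_k^t=L_k^{-1}e_k(\cdot,t)\,dx$ and $N_k(t)=t+L_k^{-1}\int_0^t\cD_k$. By \eqref{energyid}, Lemma \ref{vort}(2) and Proposition \ref{apriori}, for $\phi\in C^1(\Ob)$ and $t_1<t_2$,
\[
|\mu_k^{t_2}(\phi)-\mu_k^{t_1}(\phi)|\leq C\|\phi\|_{C^1}\left(N_k(t_2)-N_k(t_1)\right)+o(1).
\]
By Helly's theorem we may assume that $N_k$ converges pointwise to a nondecreasing function $N$. We may also assume that $\mu_k^t$ converges on a countable dense set of times containing $0$ and the jumps of $N$. The displayed inequality then shows that $\mu_k^t$ converges to a measure $\mu^t$ for every $t\geq0$.

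For smooth admissible $Y$, the definition of $V$ gives
\begin{equation}\label{jevol}
\frac d{dt}\int j\cdot Y=\int V\cdot Y-j_0\Div Y-E\cdot Y.
\end{equation}
By Proposition \ref{apriori} and the Arzel\`a-Ascoli argument, we may assume that $L_k^{-1/2}j_k(t)\rightharpoonup\omega(t)$ in $L^2$ for every $t\geq0$, with $\omega$ weakly continuous in time.

Likewise, $\partial_tJ=\curl V$ and \eqref{short} show that, along a subsequence, $J_k(t)$ converges in distributions for every $t$ to a weakly continuous limit $2\pi S^t$. By \eqref{ungauged} and Lemma \ref{JS}(2), $S^t$ is integer rectifiable without boundary. In particular $L_k^{-1/2}J_k(t)\to0$, that is,
\[
L_k^{-1/2}B_k(t)\rightharpoonup B_*(t)\equiv-\curl\omega(t)\quad\text{in }L^2.
\]
Since $|j|\leq|Du|$, lower semicontinuity shows that
\[
\nu^t\equiv\mu^t-e_*(t)\,dx\geq0,\qquad\text{where }e_*=\tfrac12\left(|\omega|^2+|B_*|^2\right).
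\]

We have $e^0\leq e+|A||Du|+\frac12|A|^2$. After division by $L$, the last two terms are bounded in $L^{3/2}$, by \eqref{gauge}. Lemma \ref{JS}(2) therefore bounds $\pi|S^t|$ by $\nu^t$ plus an absolutely continuous measure. Since $|S^t|$ is singular, $\pi|S^t|\leq\nu^t$.

\subsection{The equation for the regular part}
We may assume that $L_k^{-1/2}j_{0,k}\rightharpoonup\omega_0$ and $L_k^{-1/2}E_k\rightharpoonup E_*$ in $L^2(\Omega\times(0,t^*))$ for every $t^*$.

\begin{prop}\label{regular}
The field $\omega$ is smooth for $t>0$ and solves \eqref{omegaeq}. Set
\[
p_*=\omega_0\,\omega+E_*\times B_*,\qquad T_*=(e_*-|B_*|^2)I-\omega\otimes\omega+B_*\otimes B_*.
\]
Then $p_*\cdot n=0$ on $\partial\Omega$, and for admissible $X$,
\begin{equation}\label{regid}
\partial_te_*=\Div p_*-\omega_0^2-|E_*|^2,\qquad\int_\Omega T_*:\nabla X=\int_\Omega p_*\cdot X.
\end{equation}
\end{prop}
\begin{proof}
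Pass to the limit in \eqref{charge} and in the second equation of \eqref{reduced}, using the boundary conditions. For a.e. $t$ and all $\zeta,Y$ smooth on $\Ob$,
\[
\int\omega_0\zeta=-\int\omega\cdot\nabla\zeta,\qquad\int E_*\cdot Y=\int\curl\omega\cdot\curl Y+\omega\cdot Y.
\]
If $Y\cdot n=0$ and $\curl Y\times n=0$ on $\partial\Omega$, then \eqref{jevol} gives
\[
\frac d{dt}\int\omega\cdot Y=\int\omega\cdot(\Delta Y-Y).
\]
Let $Y$ run through an eigenbasis of $\Delta$ for these boundary conditions. We see that $\omega(t)=e^{t(\Delta-1)}\omega(0)$, which proves the first assertion. Moreover
\[
\omega_0=\Div\omega,\qquad E_*=\omega-\curl B_*,\qquad\partial_t\omega=\nabla\omega_0-E_*,\qquad\partial_tB_*=\curl E_*.
\]
The first identity in \eqref{regid} follows by differentiation, and so does
\[
\Div T_*=\omega\times\curl\omega-\omega_0\,\omega+\curl B_*\times B_*=-p_*.
\]
The conditions $\omega\cdot n=0$ and $B_*\times n=0$ give $p_*\cdot n=0$ and $X\cdot T_*n=0$.
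\end{proof}

This completes the proof of Theorem \ref{main}(1).

\subsection{Convergence away from the vortices}
Call $t>0$ a \emph{good time} if $\cD_k(t)/L_k$ is bounded along some subsequence, and call any such subsequence \emph{good}. By Fatou's lemma, a.e. $t$ is good. For $t>0$ define
\[
z_k=L_k^{-1/2}D_ku_k-iu_k\omega.
\]
Then $\langle iu_k,z_k\rangle\rightharpoonup0$ in $L^2$. Along a good subsequence, Lemma \ref{slice} shows that $L_k^{-1/2}B_k\to B_*$ strongly in $L^2$, and that $L_k^{-1/2}A_k$ is precompact in $C^0(\Ob)$. Expanding the square, we obtain
\begin{equation}\label{remainder}
\left(\tfrac12|z_k|^2+L_k^{-1}W_k\right)dx\to\nu^t.
\end{equation}

\begin{prop}\label{away}
Let $U\subset\Ob$ be relatively open. If $|u_k(\cdot,t)|\geq1/2$ on $U$ along a good subsequence, then $\nu^t(U)=0$.
\end{prop}
\begin{proof}
We may assume that $U$ is a ball or a half ball in a chart, and write $u=\rho e^{i\varphi}$ there. By \eqref{almost},
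\begin{gather*}
\Div\left(\rho^2\nabla\varphi+(1-\rho^2)b\right)=\langle iu,f\rangle,\\
-\Delta\rho+\rho|\nabla\varphi|^2=\ep^{-2}\rho(1-\rho^2)-\rho^{-1}\langle u,R\rangle,
\end{gather*}
with $\partial_n\rho=\partial_n\varphi=b\cdot n=0$ on $U\cap\partial\Omega$. Let $\zeta$ be a cut-off function with compact support in $U$; it need not vanish on $\partial\Omega$.

Subtract the mean from $\varphi$ and divide by $L^{1/2}$. Along a subsequence, the resulting functions $\tilde\varphi_k$ converge to some $\tilde\varphi$, weakly in $H^1$ and strongly in $L^2$. Test the first equation against $\zeta^2(\tilde\varphi_k-\tilde\varphi)$. Since $\|(1-\rho^2)b\|_2$ is negligible, and $\rho^2\nabla\tilde\varphi\to\nabla\tilde\varphi$ in $L^2$, we get
\[
\int\zeta^2\rho^2|\nabla(\tilde\varphi_k-\tilde\varphi)|^2\to0.
\]
Testing the second equation against $\zeta^2(1-\rho)$ gives, up to a negligible error,
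\[
\int\zeta^2\left(|\nabla\rho|^2+W\right)\leq C\int\zeta^2(1-\rho)|\nabla\varphi|^2.
\]
The right-hand side is $o(L)$, because $\zeta\nabla\tilde\varphi_k$ converges in $L^2$, while $1-\rho$ is bounded and tends to zero in measure.

Along a further subsequence $L^{-1/2}(\nabla\varphi-A)$ converges in $L^2_{\rm loc}(U)$. The limit is $\omega$, since $j=\rho^2(\nabla\varphi-A)$. Hence $z_k\to0$ in $L^2_{\rm loc}(U)$, and \eqref{remainder} concludes the proof.
\end{proof}

\section{Convergence of solutions II: The singular part}
We begin with a general fact about vector measures.

\begin{lemm}\label{divmeasure}
Let $\nu$ be a Radon measure on an open subset of $\RR^d$. Suppose that $Z\in L^1(\nu;\RR^d)$ satisfies $|\int Z\cdot\nabla\zeta\,d\nu|\leq C\|\zeta\|_\infty$ for all $\zeta\in C^1_c$.
\begin{enumerate}
\item If $\Gamma$ is a $C^1$ submanifold, then $Z$ is tangent to $\Gamma$ at $\nu$-a.e. point of $\Gamma$.
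\item If $\nu$ is singular with respect to Lebesgue measure and has positive upper $1$-density $\nu$-a.e., then $\nu\llcorner\{Z\neq0\}$ is concentrated on a countably $1$-rectifiable set.
\end{enumerate}
\end{lemm}
\begin{proof}
Choose $\psi\in C^1_c(\RR)$ with $\psi(0)=0$ and $\psi'(0)=1$. For a $C^1$ function $w$, test with $\delta\psi(w/\delta)\zeta$ and let $\delta\to0$. This gives $\int_{\{w=0\}}\zeta\,Z\cdot\nabla w\,d\nu=0$. Applying this to local defining functions of $\Gamma$ proves (1).

For (2), we use the following case of \cite[Theorem 1.5]{adhr}: a divergence-free vector measure, restricted to the set where its total variation has positive upper $1$-density, is concentrated on a countably $1$-rectifiable set. Locally, let $Z'\in L^1$ be the gradient of the Newtonian potential of the measure $\Div(Z\nu)$. Then $Z\nu-Z'dx$ is divergence free, with total variation $|Z|\nu+|Z'|dx$. This has positive upper $1$-density at $\nu$-a.e. point of $\{Z\neq0\}$.
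\end{proof}

\begin{prop}\label{singular}
Let $t$ be a good time. Then conclusion (2) of Theorem \ref{main} holds at $t$. Along every good subsequence,
\begin{equation}\label{tensorlimit}
\langle z_k\otimes z_k\rangle\,dx\to P\,\nu^t,\qquad\text{where }P=I-\tau\otimes\tau.
\end{equation}
\end{prop}
\begin{proof}
Fix a good subsequence. Constants may now depend on it and on $t$.

\vskip2mm
\noindent\textbf{Step 1: Density bounds.}
We have $L^{-1/2}\nabla u=z+iu(\omega+L^{-1/2}A)$, where the last factor is uniformly bounded. Hence each of the two functions $L^{-1}e^0$ and $\frac12|z|^2+L^{-1}W$ is at most twice the other, plus a constant. By \eqref{remainder} and Proposition \ref{mono}, $\nu^t(\mathbb B_r(x))\leq Cr$.

Suppose that $\nu^t(\mathbb B_r(x))<\eta r/100$ for some $x\in\Ob$ and some sufficiently small $r$. Then for large $k$,
\[
\int_{\mathbb B_{r/2}(x)\cap\Omega}e_k^0\leq\frac{4\eta r}{100}L_k.
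\]
Counting both sheets of the double, we get $m(x',r/5)\leq\eta L_k/2$ for all $x'\in\Ob\cap\mathbb B_{r/4}(x)$. By Corollary \ref{etacoro} and Proposition \ref{away}, $x\notin\Sigma_t$. Thus
\begin{equation}\label{density}
\frac{\eta r}{100}\leq\nu^t(\mathbb B_r(x))\leq Cr\qquad\text{for all }x\in\Sigma_t\text{ and all small }r.
\end{equation}
It follows that $\cH^1(\Sigma_t)<\infty$, and that $\nu^t$ is comparable to $\cH^1\llcorner\Sigma_t$.

\vskip2mm
\noindent\textbf{Step 2: Rectifiability.}
By \eqref{remainder}, along a further subsequence $\langle z_k\otimes z_k\rangle\,dx\to G\nu^t$, where $G$ is symmetric, $G\geq0$ and $\tr G\leq2$. The matrix $\Pi=I-G$ satisfies
\begin{equation}\label{trace}
\Pi\leq I,\qquad\tr\Pi\geq1,
\end{equation}
and $L_k^{-1}T_k\,dx\to T_*\,dx+\Pi\nu^t$. If $X$ is admissible, then $A_0\times X$ is normal to $\partial\Omega$. So \eqref{stressid}, Lemma \ref{vort}(1) and \eqref{regid} give
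\begin{equation}\label{bddvar}
\left|\int\Pi:\nabla X\,d\nu^t\right|\leq C\|X\|_\infty.
\end{equation}

Let $w$ be a smooth defining function of $\Omega$, and let $\psi$ be as in the previous proof. For any smooth $Y$, the field $\delta\psi(w/\delta)Y$ vanishes on $\partial\Omega$ and is therefore admissible. Letting $\delta\to0$ in \eqref{bddvar}, we find
\begin{equation}\label{normal}
\Pi n=0\qquad\nu^t\text{-a.e. on }\partial\Omega.
\end{equation}

Now choose finitely many smooth admissible fields $Y_l$ which span $\RR^3$ at every point of $\Omega$, and span the tangent plane at every point of $\partial\Omega$. Taking $X=\zeta Y_l$ in \eqref{bddvar}, we see that each $Z_l=\Pi Y_l$ satisfies the hypothesis of Lemma \ref{divmeasure} on $\RR^3$. By \eqref{trace} and \eqref{normal}, at $\nu^t$-a.e. point some $Z_l$ is nonzero. Lemma \ref{divmeasure}(2) and \eqref{density} show that $\Sigma_t$ is countably $1$-rectifiable, and that $\nu^t=\theta\cH^1\llcorner\Sigma_t$ with $\theta\geq\eta/200$. The description of $S^t$ follows from $\pi|S^t|\leq\nu^t$.

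\vskip2mm
\noindent\textbf{Step 3: The stress.}
Cover almost all of $\Sigma_t$ by countably many $C^1$ curves. By Lemma \ref{divmeasure}(1), each $Z_l$ is parallel to $\tau$ almost everywhere. Together with \eqref{normal}, this shows that the range of $\Pi$ is spanned by $\tau$. Since $\Pi$ is symmetric, \eqref{trace} forces $\Pi=\tau\otimes\tau$. Thus $G=P$. This limit does not depend on the further subsequence, so \eqref{tensorlimit} holds.
\end{proof}

\section{The law of motion}
Let $\bar\nu=\nu^t\,dt$. Limits of measures in this section are taken on $\Ob\times(0,\infty)$.

\subsection{The velocity}
\begin{lemm}\label{velocity}
Along a subsequence, there are a vector field $v$ with $Pv=v$ and a measure $\bar\cD\geq|v|^2\bar\nu$, of finite mass on bounded time intervals, such that
\begin{align*}
L_k^{-1}T_k\,dx\,dt&\to T_*\,dx\,dt+\tau\otimes\tau\,\bar\nu,\\
L_k^{-1}p_k\,dx\,dt&\to p_*\,dx\,dt-v\,\bar\nu,\\
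L_k^{-1}\left(|D_tu_k|^2+|E_k|^2\right)dx\,dt&\to\left(\omega_0^2+|E_*|^2\right)dx\,dt+\bar\cD.
\end{align*}
\end{lemm}
\begin{proof}
Fix a compact interval $I\subset(0,\infty)$ and a continuous matrix field $Y$ on $\Ob$. The functions
\[
g_k(t)=\|L_k^{-1/2}B_k-B_*\|_2^2+\left|\int\langle z_k\otimes z_k\rangle:Y\,dx-\int P:Y\,d\nu^t\right|
\]
are uniformly bounded on $I$. For each $K$, Proposition \ref{singular} and the strong convergence noted before \eqref{remainder} give $g_k\mathbf 1_{\{\cD_k\leq KL_k\}}\to0$ almost everywhere. The set $\{t\in I:\cD_k>KL_k\}$ has measure at most $C/K$. Hence $g_k\to0$ in $L^1(I)$. It follows that
\[
\langle z_k\otimes z_k\rangle\,dx\,dt\to P\bar\nu,\qquad L_k^{-1/2}B_k\to B_*\text{ in }L^2(\Omega\times I),
\]
which gives the first limit.

Put $z_{0,k}=L_k^{-1/2}D_tu_k-iu_k\omega_0$, and let $\bar\cD$ be a weak limit of $|z_{0,k}|^2+|L_k^{-1/2}E_k-E_*|^2$. Both $\langle iu_k,z_{0,k}\rangle$ and $\langle iu_k,z_k\rangle$ tend weakly to zero. Expanding the products gives the third limit. It also shows that $L_k^{-1}p_k-p_*$ has the same limit $\bar p$ as $\langle z_{0,k},z_k\rangle$. For continuous $X$ and compactly supported continuous $\phi\geq0$,
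\[
\left|\int\phi X\cdot d\bar p\right|^2\leq\int\phi\,d\bar\cD\int\phi|PX|^2\,d\bar\nu.
\]
By the Riesz representation theorem, $\bar p=-v\bar\nu$ with $Pv=v$ and $|v|^2\bar\nu\leq\bar\cD$.
\end{proof}

\subsection{The space-time vorticity}
Let $\bar J=2\pi S^t\,dt$, and define $F$ by
\[
F\bar\nu=j_M\times\bar J,\qquad\text{that is,}\qquad F=\frac{2\pi q}{\theta}\,j_M\times\tau.
\]
In particular $|F|\leq2|j_M|$, and $F=0$ on $\partial\Omega$.

\begin{lemm}\label{spacetime}
Along a subsequence, there is a vector measure $\bar V\ll\bar\nu$ on $\Omega\times(0,\infty)$ with the following properties.
\begin{enumerate}
\item Let $Y,Y'$ be Lipschitz fields on $\Ob\times(0,\infty)$ with compact support, such that $Y\times n=0$ and $Y'\cdot n=0$ on $\partial\Omega$. Then
\[
\iint J_k\cdot Y\to\int Y\cdot d\bar J,\qquad\iint V_k\cdot Y'\to\int Y'\cdot d\bar V.
\]
\item The two-form given by $(X,X')\mapsto\bar J\cdot(X\times X')$ and $(\partial_t,X)\mapsto\bar V\cdot X$ is $2\pi$ times the dual of an integer rectifiable $2$-current.
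\end{enumerate}
\end{lemm}
\begin{proof}
By \eqref{gauge} and Proposition \ref{apriori}, the four-dimensional Ginzburg-Landau energy of $u_k$ is $O(L_k)$ on bounded time intervals. Apply Lemma \ref{JS}(2) in the interior and in the reflected boundary charts. In view of \eqref{ungauged}, this yields $\bar V$, with finite mass up to $\partial\Omega$, and proves (2).

For (1), extend the test fields as in Lemma \ref{vort}. It remains to check that the hyperplane $\{y^3=0\}$ contributes nothing in the limit. At almost every point of the limit current lying in this hyperplane, its tangent plane is contained in the hyperplane. The dual two-form there is thus divisible by $dy^3$. It therefore pairs to zero with our test fields, whose components involving the index $3$ vanish on $\{y^3=0\}$.

Finally, let $\mathcal K\subset\Omega\times(0,\infty)$ be compact and null for both $\bar\nu$ and Lebesgue measure. We have $e^0\leq2e+|A|^2$, and $L^{-1}|A|^2$ is bounded in $L^3$. Applying Lemma \ref{vort}(2) on neighborhoods shrinking to $\mathcal K$, we get $|\bar V|(\mathcal K)\leq C/\Lambda$ for every $\Lambda\geq1$. So $|\bar V|(\mathcal K)=0$. By (2), $\bar V$ is carried by a Lebesgue null set, and hence $\bar V\ll\bar\nu$.
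\end{proof}

We can now pass to the limit in \eqref{energyid} and subtract the first identity in \eqref{regid}. The result is
\begin{equation}\label{limitenergy}
\int\partial_t\phi+v\cdot\nabla\phi\,d\bar\nu=\int\phi\,d\bar\cD+\int\phi\,j_M\cdot d\bar V
\end{equation}
for all $\phi\in C^1_c(\RR^3\times(0,\infty))$. No boundary condition is needed on $\phi$, because $p\cdot n=p_*\cdot n=A_0\cdot n=0$.

\begin{prop}\label{transport}
We have $v\cdot n=0$ at $\bar\nu$-a.e. point of $\partial\Omega\times(0,\infty)$, and $\bar V=v\times\bar J$. Consequently
\[
-j_M\cdot\bar V=F\cdot v\,\bar\nu.
\]
\end{prop}
\begin{proof}
By \eqref{limitenergy}, Lemma \ref{divmeasure}(1) applies, locally in time, to the measure $\bar\nu$ and the field $Z=\partial_t+v$. Taking $\Gamma=\partial\Omega\times(0,\infty)$ gives the first assertion.

The current in Lemma \ref{spacetime}(2) is carried by countably many $C^1$ surfaces, and its mass is absolutely continuous with respect to $\bar\nu$. So $Z$ is tangent to it almost everywhere, and the contraction of the dual two-form with $Z$ vanishes. This means that
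\[
\bar V\cdot X+\bar J\cdot(v\times X)=0\qquad\text{for all }X,
\]
which is $\bar V=v\times\bar J$. Finally, $-j_M\cdot(v\times\bar J)=v\cdot(j_M\times\bar J)$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
Parts (1) and (2) were proved in Sections 6 and 7. Define $\kappa=v-F$, so that \eqref{law} holds. By Lemma \ref{velocity} and Proposition \ref{transport}, $\kappa$ is square integrable on bounded time intervals, normal to $\Sigma_t$, and tangent to $\partial\Omega$ on the boundary.

Let $X$ be admissible and $\zeta\in C^1_c(0,\infty)$. Multiply \eqref{stressid} by $\zeta(t)/L_k$, integrate in time, and pass to the limit by Lemmas \ref{velocity} and \ref{spacetime}. After subtracting the second identity in \eqref{regid}, we obtain
\[
\int\zeta\,\Div_{\Sigma_t}X\,d\bar\nu=-\int\zeta\,v\cdot X\,d\bar\nu+\int\zeta\,X\cdot d(j_M\times\bar J)=-\int\zeta\,\kappa\cdot X\,d\bar\nu.
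\]
Letting $X$ run through a countable dense family proves \eqref{firstvar} for a.e. $t$.

For \eqref{brakke}, first let $t_1>0$. Multiply \eqref{energyid} by $\phi/L_k$ and integrate over $\Omega\times(t_1,t_2)$. The terms at $t_1$ and $t_2$ converge by part (1). By \eqref{short}, the terms containing $p_k$ and $V_k$ do not concentrate near $t_1$ or $t_2$, so they converge as well. The dissipation is lower semicontinuous on the open interval. Subtracting \eqref{regid}, and using $\bar\cD\geq|v|^2\bar\nu$ and Proposition \ref{transport}, we get
\[
\left[\int\phi\,d\nu^t\right]_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\partial_t\phi+v\cdot\nabla\phi-\phi|v|^2+\phi\,F\cdot v\,d\nu^tdt.
\]
Since $|v|^2-F\cdot v=\kappa\cdot v$, this is \eqref{brakke}.

To reach $t_1=0$, note that \eqref{energyid} and \eqref{short} give $\mu^t(\phi(\cdot,t))\leq\mu^0(\phi(\cdot,0))+Ct^{1/2}$ for small $t$. Also, $\int\phi\,e_*(t)$ is lower semicontinuous at $t=0$, because $\omega$ and $\curl\omega$ are weakly continuous in $L^2$. Hence
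\[
\limsup_{t\downarrow0}\int\phi\,d\nu^t\leq\int\phi\,d\nu^0,
\]
and we may let $t_1\downarrow0$.

Lastly, the identity $\partial_tJ_k=\curl V_k$ passes to the limit. By Proposition \ref{transport} it becomes $\partial_tS^t=\curl(v\times S^t)$.\qed

\end{document}
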